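\documentclass{article}

\usepackage[totalheight=21.8 true cm, totalwidth=15 true cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{theononumber}{Theorem}
\newtheorem*{conjmatzat}{Matzat's Conjecture}

\renewcommand{\labelenumi}{{\rm (\roman{enumi})}}
\newcommand{\de}{\delta}
\newcommand{\kb}{\overline{k}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fj}{\mathfrak{j}}
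\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}

\title{Picard-Vessiot connections on torsors and\\ Matzat's conjecture beyond function fields of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a differential field of characteristic zero with algebraically closed constants $k$, such that $0<\trdeg(K/F)<|K|$ for some differential subfield $F\supseteq k$. We prove that the absolute differential Galois group of $K$ is a free proalgebraic group if and only if the ordinary absolute Galois group of $K$ is free of rank $|K|$, and that its identity component is always that of a free proalgebraic group. Matzat's conjecture is a special case. We also prove its analog for non-compact Riemann surfaces.
\end{abstract}

\section*{Introduction}

Let $K$ be a differential field of characteristic zero whose field of constants $k$ is algebraically closed. The linear differential equations over $K$ are governed by a proalgebraic group $\Gamma_K$ over $k$, the absolute differential Galois group. Its group of components $\Gamma_K/\Gamma_K^o$ is the ordinary absolute Galois group $\Gal(K)$. For function fields of curves, Matzat predicted the following.

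\begin{conjmatzat}
If $K/k$ is finitely generated of transcendence degree one, then $\Gamma_K$ is a free proalgebraic group on $|K|$ generators.
\end{conjmatzat}

For $k$ of infinite transcendence degree over $\mathbb{Q}$, this was proved for $K=k(x)$ by Bachmayr, Harbater, Hartmann and Wibmer (\cite{BHHWa}, \cite{BHHWb}) and for all curves by Wibmer (\cite{Wib23}). Feng and Wibmer (\cite{FW}) then removed the restriction on $k$, so the conjecture is now a theorem. Variants for regular singular equations over $k(x)$ were obtained in \cite{Wib24} and \cite{BW}. All these results concern finitely generated fields of transcendence degree one over the constants. In this article we drop both the finite generation and the restriction to transcendence degree one.

We say that a differential field $K$ with constants $k$ is \emph{of geometric type} if it has a differential subfield $F\supseteq k$ with
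$$0<\trdeg(K/F)<|K|.$$
Nothing is assumed about $F$. Examples are all non-constant differential fields that have finite transcendence degree over $k$ or are differentially finitely generated over $k$, all transcendental Picard-Vessiot extensions of arbitrary differential fields, and all algebraic extensions of these (Lemma \ref{lemma: examples}). Our main result is the following.

\begin{theononumber}[Theorem \ref{theo: main}]
Let $K$ be of geometric type, with algebraically closed constants $k$, and let $\Gamma$ be the free proalgebraic group over $k$ on a set of cardinality $|K|$.
\begin{enumerate}
\item $\Gamma_K$ is a free proalgebraic group if and only if $\Gal(K)$ is a free profinite group of rank $|K|$. In this case $\Gamma_K\simeq\Gamma$.
\item If $\Gal(K)$ is projective, then it is isomorphic to a closed subgroup of $\Gamma/\Gamma^o$, and $\Gamma_K$ is isomorphic to the preimage in $\Gamma$ of any such subgroup.
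\item In all cases $\Gamma_K^o\simeq\Gamma^o$.
\item Any two derivations that make $K$ a differential field of geometric type with constants $k$ have isomorphic absolute differential Galois groups.
\end{enumerate}
\end{theononumber}

For example, $\Gamma_K$ is free whenever $K$ is a one-variable function field over an algebraically closed \emph{differential} field $F\supseteq k$, such as $K=\overline{\CC(x)}(e^x)$. Matzat's conjecture is the case $F=k$. Freeness also holds for the maximal abelian extension of such a field and, by the same method, for the field of meromorphic functions on any connected Riemann surface. Some hypothesis on $K$ is needed: (iii) fails for $k((x))$, whose absolute differential Galois group is prosolvable (\cite[Chapter 10]{vdPS}).

The theorem is derived from a lifting theorem for connections on torsors (Theorem \ref{theo: lifting}), which holds over any field of constants of characteristic zero. It implies, for instance, that every connected linear algebraic group over $\mathbb{Q}$ is a differential Galois group over $\mathbb{Q}(x)$. The proof of the lifting theorem has two parts.
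\begin{enumerate}
\item For a connected algebraic group $N$ we give a finite list of polar parts such that no proper subgroup of $N$ is compatible with all of them.
\item We construct enough differential embeddings of $K$ into Laurent series fields to realize all these polar parts with one connection, at places where a given Picard-Vessiot extension is non-singular.
\end{enumerate}
We use neither patching nor specialization, and we do not use Matzat's conjecture. So the argument also gives a direct algebraic deduction of that conjecture from Douady's theorem (\cite{Dou}) on the freeness of $\Gal(k(x))$.

Several ingredients come from earlier work. Forcing a Galois group by prescribing local behavior at several points is a known approach to the inverse problem over $k(x)$, going back to Ramis and to Mitschi and Singer; see \cite{MS} and especially \cite{CMS}. Our one irregular polar part is built from Kostant's cyclic element (\cite{Kos}), as is the connection of Frenkel and Gross (\cite{FG}). The formalism of differential torsors is from \cite{BHHW18}, and Picard-Vessiot structures on particular non-trivial torsors were studied in \cite{JL}. Embedding problems over curves were solved in special cases in \cite{Obe}, and by patching in \cite{BHHW18} and \cite{BHHP}. The last paper also treats split problems over large fields of constants of infinite transcendence degree. Finally, we rely on the characterization of free proalgebraic groups by embedding problems from \cite{Wib20} and \cite{BHHWa}.

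The article has two sections. The first proves the lifting theorem. The second deduces the results on absolute differential Galois groups.

\section{Picard-Vessiot connections on torsors}

\subsection{Notation and connections}

All fields have characteristic zero, and $(K,\de)$ is a differential field with field of constants $k$. In this section $k$ need not be algebraically closed. The derivation extends uniquely to the algebraic closure $\Kb$, whose field of constants is $\kb$. Laurent series fields carry the derivation $\frac{d}{dt}$. Picard-Vessiot extensions may be defined by infinitely many equations, as in \cite[Section 2.2]{BHHWa}. Their transcendence degree is the dimension of their Galois group.

Proalgebraic groups are affine group schemes, and algebraic groups are those of finite type. We regard algebraic groups as matrix groups and denote their Lie algebras by the corresponding gothic letters. A closed normal subgroup $N'$ of a proalgebraic group $G$ is \emph{coalgebraic} if $G/N'$ is algebraic. If a closed normal subgroup $N$ of $G$ is algebraic, there is a coalgebraic $N'$ with $N\cap N'=1$ (\cite[Lemma 2.7]{Wib20}), and then
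\begin{equation}\label{eq: fibre product}
G\simeq G/N'\times_{G/NN'}G/N.
\end{equation}

Let $G$ be a proalgebraic group over $k$ and let $X=\Spec(K[X])$ be a right $G$-torsor over $K$. A \emph{connection} on $X$ is a derivation $\nabla$ of $K[X]$ that extends $\de$ and commutes with the action of $G$. For a closed normal subgroup $N$, it restricts to a connection on the $G/N$-torsor $X/N=\Spec(K[X]^N)$, and we call $\nabla$ a \emph{lift} of this restriction. We call $\nabla$ \emph{Picard-Vessiot} if $K[X]$ is a simple differential ring with constants $k$. In this case $K[X]$ is a Picard-Vessiot ring with differential Galois group $G$. In particular, it is a domain and its field of fractions $K(X)$ has constants $k$. Every Picard-Vessiot ring arises in this way. For algebraic $G$ these facts are in \cite[Section 1]{BHHW18}, and the general case follows by passing to the limit over the algebraic quotients of $G$.

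Assume now that $G$ is algebraic. Let $M/K$ be an extension of differential fields and $x\in X(M)$. The point $x$ identifies $M[X]$ with $M\otimes_kk[G]$, and $\nabla-\de\otimes1$ becomes a right invariant vector field. So if $W$ is the matrix of coordinate functions on $G$, then $\nabla(W)=A_xW$ for a unique
$$A_x=A_x(\nabla)\in\fg\otimes_kM,$$
the \emph{matrix of $\nabla$ at $x$}. Every element of $\fg\otimes_kM$ comes from a connection on $X_M$. For $g\in G(M)$ we have $A_{xg}=(A_x)^g$, where
$$A^g=g^{-1}Ag-g^{-1}\de(g).$$
The point $x$ is \emph{horizontal} if $x\colon K[X]\to M$ commutes with the derivations, or equivalently, if $A_x=0$. Two horizontal points therefore differ by an element of $G$ with constant entries.

Let $N$ be a closed normal subgroup of $G$ and $Z=X/N$. If $z\in Z(M)$ is horizontal, the fibre $X_z=\Spec(K[X]\otimes_{K[Z]}M)$ is an $N$-torsor over $M$ with a connection. The matrix at a point of $X_z$ is the same whether it is computed in $X_z$ or in $X$.

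\begin{lemma}\label{lemma: lifts}
Let $G$ be algebraic. Every connection on $Z=X/N$ has a lift $\nabla_0$ to $X$. The lifts are the derivations $\nabla_0+b$, with $b$ in the $K$-vector space $\fn_X$ of $G$-equivariant $K[Z]$-linear derivations of $K[X]$. Every $x\in X(M)$ defines an isomorphism $x^*\colon\fn_X\otimes_KM\to\fn\otimes_kM$, and $A_x(\nabla_0+b)=A_x(\nabla_0)+x^*(b)$.
\end{lemma}
\begin{proof}
Over $\Kb$ the torsor is trivial, and a lift exists because $\fg\to\fg/\fn$ is surjective. Restrict it to a map $K[X]\to K[X]\otimes_K\Kb$ and compose with $1\otimes\lambda$, where $\lambda\colon\Kb\to K$ is $K$-linear with $\lambda(1)=1$. The result is a lift over $K$. The description of all lifts is clear. The formation of $\fn_X$ commutes with field extension, and $x$ identifies $\fn_X\otimes_KM$ with the space of right invariant vector fields that annihilate $M[G/N]$. This space is $\fn\otimes_kM$.
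\end{proof}

\begin{lemma}\label{lemma: integral}
A differential domain that is integral over a simple differential subring is simple. In particular, if $k=\kb$ and $G$ is a connected algebraic group, a Picard-Vessiot connection on $X$ remains Picard-Vessiot over $\Kb$.
\end{lemma}
\begin{proof}
In an integral extension of domains, a non-zero ideal has non-zero intersection with the subring. This proves the first claim. If $G$ is connected, then $\Kb[X]\simeq\Kb[G]$ is a domain, so it is simple. Being finitely generated over $\Kb$, it has constants $k$ (\cite[Lemma 1.17]{vdPS}).
\end{proof}

\begin{defi}
Let $M$ be a differential field and let $J\leq N$ be algebraic groups over a field of constants of $M$. An element $A\in\fn\otimes M$ \emph{reduces to $J$} if there is $g\in N(\Mb)$ such that $A^g\in\fj\otimes\Mb$ and the point $gJ$ of $N/J$ is $M$-rational.
\end{defi}

The conditions on $g$ depend only on the coset $gJ(\Mb)$. The property is preserved if we replace $A$ by $A^h$ with $h\in N(M)$, if we enlarge $J$, or if we apply a morphism of algebraic groups to both $A$ and $J$.

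\begin{lemma}\label{lemma: reduction}
Let $\Omega$ be a differential field with constants $\kb$, let $N$ be an algebraic group over $\kb$ and let $Y$ be an $N$-torsor over $\Omega$ with a connection that is not Picard-Vessiot. Then there is a proper closed subgroup $J$ of $N$ such that $A_x$ reduces to $J$ for every differential field extension $M/\Omega$ and every $x\in Y(M)$.
\end{lemma}
\begin{proof}
By \cite[Prop.~1.15]{BHHW18}, there are a closed subgroup $J$ and a $J$-subtorsor $Y'\subseteq Y$ to which the connection restricts as a Picard-Vessiot connection. By assumption $J\neq N$. Choose $g\in N(\Mb)$ with $xg\in Y'(\Mb)$. Then $(A_x)^g=A_{xg}\in\fj\otimes\Mb$. For $\sigma\in\Gal(M)$ we also have $x\sigma(g)\in Y'(\Mb)$, so $\sigma(g)J=gJ$.
\end{proof}

\subsection{Polar parts that exclude all proper subgroups}

In this subsection $C$ is an algebraically closed field, $M=C((t))$ and $N$ is a connected algebraic group over $C$ with unipotent radical $U$. The \emph{polar part} of an element of $\fn((t))=\fn\otimes_CM$ is the sum of its terms of negative degree. We start with a classical normal form (cf.\ \cite{BV}).

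\begin{lemma}\label{lemma: normal form}
Let $G$ be an algebraic group over any field $C_0$, and let $a\in\fg$ be such that no positive integer is an eigenvalue of $\ad(a)$. If $A\in\frac at+\fg[[t]]$, then $A^g=\frac at$ for some $g\in G(C_0[[t]])$.
\end{lemma}
\begin{proof}
Suppose that $A\equiv\frac at+t^{j-1}b \bmod t^j$ with $j\geq1$ and $b\in\fg$. Solve $(j-\ad(a))c=b$ in $\fg$ and put $g_j=\exp(t^jc)\in G(C_0[[t]])$. Then
$$A^{g_j}\equiv\tfrac at+t^{j-1}(b+[a,c]-jc)=\tfrac at\mod t^j.$$
Doing this for $j=1,2,\ldots$ gives a convergent product $g=g_1g_2\cdots$.
\end{proof}

Call $a\in\fn$ \emph{non-resonant} if there is no representation of $N$ in which two eigenvalues of $a$ differ by a non-zero integer. Nilpotent elements are non-resonant.

\begin{lemma}\label{lemma: simple pole}
Let $A\in\fn((t))$ have polar part $\frac at$ with $a$ non-resonant. If $A$ reduces to a closed subgroup $J$, then $\fj$ contains an $N(C)$-conjugate of $a$.
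\end{lemma}
\begin{proof}
The eigenvalues of $\ad(a)$ are differences of eigenvalues of $a$ in a faithful representation. So by Lemma \ref{lemma: normal form} we may assume that $A=\frac at$. By Chevalley's theorem, $J$ is the stabilizer of a line $Cv$ in a representation $V$ of $N$. Let $g\in N(\Mb)$ give the reduction. The line spanned by $gv$ is defined over $M$. It is stable under $\de-A$, because
$$(\de-A)(gv)=-gA^gv\in\Mb\, gv.$$
Choose a generator $u=\sum_{j\geq0}u_jt^j\in V[[t]]$ of this line with $u_0\neq0$. Then $t\de(u)-au=\mu u$ for some $\mu\in C[[t]]$. After multiplying $u$ by the series $\rho\in1+tC[[t]]$ with $t\de(\rho)=(\mu(0)-\mu)\rho$, we may assume that $\mu\in C$. Comparing coefficients gives $au_j=(j-\mu)u_j$. As $a$ is non-resonant, $u_j=0$ for $j>0$.

Thus the point $[gv]=[u_0]$ of $\mathbb{P}(V)$ is $C$-rational. It lies in the orbit of $[v]$, which is a locally closed subvariety over $C$, so $[u_0]=g_0[v]$ for some $g_0\in N(C)$. Since $a$ stabilizes $Cu_0$, we find $g_0^{-1}ag_0\in\fj$.
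\end{proof}

Choose a Levi subgroup of $N$, a maximal torus $T$ of it, a system of simple roots, and non-zero root vectors $e_\alpha$. A \emph{test triple} for $N$ is a triple $(s,e,f)\in\fn^3$ obtained from such choices as follows:
\begin{itemize}
\item $s\in\mathfrak{t}$ satisfies $d\chi(s)\notin\mathbb{Z}$ for every non-trivial character $\chi$ of $T$;
\item $e=\sum e_\alpha$, where $\alpha$ runs through the simple roots;
\item $f=\sum e_{-\theta}$, where $\theta$ runs through the highest roots of the irreducible components of the root system.
\end{itemize}
A suitable $s$ exists because $C$ has infinite dimension over $\mathbb{Q}$, and it is non-resonant. Automorphisms of $N$ and extensions of $C$ take test triples to test triples. The image of $e$ in $\fn/\fu$ is regular nilpotent: it lies in exactly one Borel subalgebra, and its centralizer has dimension $\dim T$ (\cite[Section 5]{Kos}).

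\begin{lemma}\label{lemma: parabolic}
Let $(s,e,f)$ be a test triple. If $A\in\fn((t))$ has polar part $\frac{e}{t^2}+\frac ft$, then $A$ does not reduce to a proper parabolic subgroup of $N$.
\end{lemma}
\begin{proof}
Parabolic subgroups contain $U$, so we may assume that $N$ is reductive. Suppose that $g$ gives a reduction to a proper parabolic subgroup $P$. As $N/P$ is proper, $gP\in(N/P)(C[[t]])$. As $N\to N/P$ is smooth, this point lifts to $N(C[[t]])$ by Hensel's lemma. So we may assume that $g\in N(C[[t]])$. Replacing $g$ by $g\,g(0)^{-1}$ and $P$ by $g(0)Pg(0)^{-1}$, we may assume that $g\equiv1+tc \bmod t^2$ with $c\in\fn$. Then $A^g$ has polar part
$$\frac{e}{t^2}+\frac{f+[e,c]}{t},$$
so $e\in\fp$ and $f\in\fp+[e,\fn]$.

The element $e$ lies in a Borel subalgebra of $\fp$, which has to be the standard one. So $P$ is a proper standard parabolic subgroup, and there is a highest root $\theta$ such that $-\theta$ is not a root of $P$. For a simple root $\alpha$, the weight $-\theta-\alpha$ is neither a root nor zero. Hence all elements of $\fp+[e,\fn]$ have zero component along $e_{-\theta}$. This is not true for $f$, a contradiction.
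\end{proof}

\begin{prop}\label{prop: local criterion}
Let $u_1,\ldots,u_m$ be a basis of $\fu$ and let $(s_i,e_i,f_i)$, $i=1,2,3$, be test triples. Let $J$ be a closed subgroup of $N$ such that each of
$$\frac{u_1}{t},\ \ldots,\ \frac{u_m}{t},\quad\frac{s_1}{t},\quad\frac{e_2}{t},\quad\frac{e_3}{t^2}+\frac{f_3}{t}$$
is the polar part of an element of $\fn((t))$ that reduces to $J$. Then $J=N$.
\end{prop}
\begin{proof}
By Lemma \ref{lemma: simple pole}, $\fj$ contains conjugates of $u_1,\ldots,u_m$, $s_1$ and $e_2$. By Lemma \ref{lemma: parabolic}, $J$ lies in no proper parabolic subgroup. The conjugate of $s_1$ lies in the Lie algebra of a maximal torus $T$, hence in that of $J\cap T$. So no non-trivial character of $T$ is trivial on $J\cap T$, and $T\leq J$. Put $r=\dim T$.

Let $J_1$ be the image of $J$ in $N_1=N/U$. In a connected reductive group, the normalizer of a non-trivial connected unipotent subgroup lies in a proper parabolic subgroup (Borel and Tits; see \cite[Section 30.3]{Hum}). So the unipotent radical of $J_1$ is trivial, and $J_1^o$ is reductive of rank $r$. Write $\fn_1=\fj_1\oplus\mathfrak{m}$ as $J_1^o$-modules, and let $e\in\fj_1$ be the image of a conjugate of $e_2$. The kernel of $\ad(e)$ has dimension $r$ on $\fn_1$. It has dimension at least $r$ on $\fj_1$, as for every element of a reductive Lie algebra of rank $r$. So the nilpotent map $\ad(e)$ is injective on $\mathfrak{m}$. Hence $\mathfrak{m}=0$ and $N=JU$.

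The image of $\fj\cap\fu$ in $\fu/[\fu,\fu]$ is stable under $J$. Since $U$ acts trivially on $\fu/[\fu,\fu]$, it is stable under $N$. It contains conjugates of the classes of $u_1,\ldots,u_m$, so it is all of $\fu/[\fu,\fu]$. As $\fu$ is nilpotent, this implies $\fu\subseteq\fj$. Therefore $J=N$.
\end{proof}

\subsection{Laurent expansions}

The following definition records the only property of $K$ that the lifting theorem needs. For an extension $L/K$, we take $\kb$ and $\Kb$ inside $\Lb$.

\begin{defi}\label{defi: expansions}
The differential field $K$ \emph{has enough expansions} if the following holds. Let $L/K$ be a Picard-Vessiot extension with $\trdeg(L/K)<|K|$, let $S$ be a finite subset of $L\Kb$ and let $n\geq1$. Then there exist
\begin{itemize}
\item a differential subfield $K_1$ of $K$ containing $k$ and $S\cap K$,
\item a differential subfield $\Omega$ of $\Lb$ containing $K_1$, $\kb$ and $S$, with $\Lb/\Omega$ algebraic,
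\item an algebraically closed field $C\supseteq\kb$ with subfields $C_1,\ldots,C_n$, and
\item $\kb$-linear differential embeddings $\tau_1,\ldots,\tau_n\colon\Omega\to C((t))$,
\end{itemize}
such that $\tau_i(S\cap\Kb)\subseteq C_i[[t]]$ for all $i$, and $(\tau_1,\ldots,\tau_n)$ maps $K_1$ onto a dense subset of $\prod_iC_i((t))$ for the $t$-adic topology.
\end{defi}

\begin{prop}\label{prop: geometric type}
A differential field of geometric type has enough expansions.
\end{prop}
\begin{proof}
Put $\kappa=|K|$ and let $F\supseteq k$ be a differential subfield with $0<\trdeg(K/F)<\kappa$. Then $|F|=\kappa$. Let $L$, $S$ and $n$ be given, and note that $\trdeg(L/F)<\kappa$.

Let $K_1$ be the differential field generated over $F$ by one element of $K$ that is transcendental over $F$ and by the coefficients of the minimal polynomials over $K$ of the elements of $S\cap\Kb$. Write the finite extension $K_1(S\cap\Kb)$ as $K_1(y)$. After adding an element of $K_1$ to $y$, we may assume that $y$ is transcendental over $F$.

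Put $F'=F\kb$. Let $\Omega$ be the differential field generated by $F'$, $K_1$, $S$ and a transcendence basis of $L/F$. It is differentially generated over $F'$ by fewer than $\kappa$ elements. In fact $\Omega=F'(\Theta)$ for a set $\Theta$ with $|\Theta|<\kappa$. This is clear if $\kappa$ is uncountable. If $\kappa$ is countable, then $\trdeg(\Omega/F')$ is finite, so for each of the finitely many generators $u$ some field $F'(u,\de(u),\ldots,\de^j(u))$ is stable under $\de$.

\medskip
\noindent\emph{Step 1. For every finite set $Q\subseteq\Omega^\times$ there are $a\in F$ and a discrete valuation $w$ of $\Omega$, trivial on $F'$ and with uniformizer $y-a$, whose valuation ring $O$ satisfies}
$$Q\subseteq O^\times,\qquad\de(O)\subseteq O,\qquad\de(y-a)\in O^\times.$$

Let $B$ be a transcendence basis of $\Omega/F'(y)$ and $E=F'(B)$. For $a\in F$, let $O_a$ be the localization of $E[y]$ at $(y-a)$. For each finite subset $\Theta_0$ of $\Theta$, fix a primitive element $\xi$ of $E(y,\Theta_0)/E(y)$ with minimal polynomial $p$. Consider the following conditions on $a$.
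\begin{itemize}
\item Each of these polynomials $p$ has coefficients in $O_a$ and discriminant in $O_a^\times$.
\item The elements of $Q\cup Q^{-1}\cup\de(B)\cup\{\de(y)\}$ are integral over $O_a$.
\end{itemize}
These are fewer than $\kappa$ conditions, and each excludes finitely many $a$. So they exclude fewer than $\kappa$ elements of $F$.

Next, let $\Phi\in E[Y_0,Y_1]$ be irreducible with $\Phi(y,\de(y))=0$. For $b\in F$ the polynomial $\Phi(Y_0,\de(b))$ is non-zero. Otherwise $Y_1-\de(b)$ would divide $\Phi$, so $\de(y-b)=0$ and $y\in b+\kb\subseteq F'$, which is false. Hence every coset $b+\mathbb{Z}$ in $F$ contains infinitely many $a$ with $\Phi(a,\de(a))\neq0$. There are thus $\kappa$ such elements $a$, and we fix one that also satisfies the above conditions.

Let $w$ be any extension to $\Omega$ of the valuation of $O_a$, with valuation ring $O$. It is trivial on $E$, and $Q\subseteq O^\times$. By the condition on discriminants, $O_a[\xi]$ is the integral closure of $O_a$ in $E(y,\Theta_0)$ and is unramified over $O_a$. So $O\cap E(y,\Theta_0)$ is a localization of $O_a[\xi]$ with uniformizer $y-a$. As $\Omega$ is the union of the fields $E(y,\Theta_0)$, the valuation $w$ is discrete with uniformizer $y-a$.

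The derivation maps $F'[B,y]$ into $O$. Every element of $O_a$ is a quotient of two elements of $F'[B,y]$ with denominator in $O^\times$, so $\de(O_a)\subseteq O$. Differentiating $p(\xi)=0$ and using $p'(\xi)\in O^\times$ gives $\de(\xi)\in O$. Hence $\de(O)\subseteq O$. Finally, if $w(\de(y)-\de(a))$ were positive, then $\Phi(a,\de(a))\in E^\times$ would be congruent to $\Phi(y,\de(y))=0$ modulo the maximal ideal of $O$. This is impossible, so $\de(y-a)\in O^\times$.

\medskip
\noindent\emph{Step 2. The embedding attached to $w$.} Let $u\mapsto\overline{u}$ be the map from $O$ to its residue field $D$. The Taylor map
$$\tau\colon O\to D[[t]],\qquad u\mapsto\sum_{j\geq0}\overline{\de^j(u)}\,\frac{t^j}{j!}$$
is a $\kb$-linear morphism of differential rings. It takes units to units and $y-a$ to a series of order one. So it extends to a differential embedding $\tau\colon\Omega\to D((t))$ that preserves the valuation. Let $D_1\subseteq D$ be the residue field of $K_1$. Since $K_1$ is a differential field, $\tau(K_1)\subseteq D_1((t))$.

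Let $q$ be the minimal polynomial of $y$ over $K_1$. Assume that $Q$ contains $q'(y)$, the non-zero coefficients of $q$ and the non-zero elements of $S$. Then $q(a)\equiv q'(y)(a-y) \bmod (y-a)^2O$, so $q(a)\in K_1$ is a uniformizer. Hence $\tau(K_1)$ is dense in $D_1((t))$. Moreover, $\tau(q)$ has coefficients in $D_1[[t]]$, and the constant term $\overline{a}\in D_1$ of its root $\tau(y)$ is a simple root of $\tau(q)$ modulo $t$. By the existence and uniqueness in Hensel's lemma, $\tau(y)\in D_1[[t]]$. As $S\cap\Kb\subseteq K_1(y)\cap O$, we obtain $\tau(S\cap\Kb)\subseteq D_1[[t]]$.

\medskip
\noindent\emph{Step 3. Conclusion.} Carry out Steps 1 and 2 a total of $n$ times, each time adding to $Q$ the uniformizers $q(a)$ found before. The resulting valuations are pairwise inequivalent on $K_1$. Embed the $n$ fields $D$ over $\kb$ into one algebraically closed field $C$, and let $C_1,\ldots,C_n$ be the images of the fields $D_1$. The density of $K_1$ in $\prod_iC_i((t))$ now follows from weak approximation.
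\end{proof}

\begin{prop}\label{prop: Riemann surface}
Let $K$ be the field of meromorphic functions on a connected Riemann surface $\Sigma$, and let $\de$ be a non-zero meromorphic vector field. Then $K$ has enough expansions.
\end{prop}
\begin{proof}
Here $k=\CC$ and $|K|=2^{\aleph_0}$. Take $K_1=K$ and $C=C_i=\CC$. The extension $L\Kb/K$ is Picard-Vessiot. It contains a Picard-Vessiot extension $\Omega$ of $K$, for a family of fewer than $2^{\aleph_0}$ equations, that contains $S$ and a transcendence basis of $L/K$.

Remove from $\Sigma$ the zeros and poles of $\de$, the poles of the coefficients of these equations, and the poles of the coefficients of the minimal polynomials of the elements of $S\cap\Kb$. This removes fewer than $2^{\aleph_0}$ points. At a remaining point, choose a local coordinate $t$ with $\de=\frac{d}{dt}$. Laurent expansion embeds $K$ densely into $\CC((t))$, where all equations of the family have fundamental solution matrices. By the uniqueness of Picard-Vessiot extensions, the embedding extends to $\Omega$. The images of the elements of $S\cap\Kb$ are integral over $\CC[[t]]$, so they lie in $\CC[[t]]$. Now take $n$ distinct such points and apply weak approximation.
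\end{proof}

\subsection{The lifting theorem}

We first treat algebraic groups and connected kernels.

\begin{prop}\label{prop: connected kernel}
Assume that $K$ has enough expansions. Let $G$ be an algebraic group over $k$, $N$ a connected closed normal subgroup and $X$ a $G$-torsor over $K$. Fix a connection on $Z=X/N$. Let $L/K$ be a Picard-Vessiot extension with $\trdeg(L/K)<|K|$ and let $z\in Z(L)$ be horizontal. Then the connection has a lift to $X$ that induces a Picard-Vessiot connection on the $N$-torsor $X_z$ over $L$.
\end{prop}
\begin{proof}
Fix a lift $\nabla_0$, a point $x_0\in X(\Kb)$ and a test triple $(s,e,f)$ for $N_{\kb}$. The unipotent radical $U$ of $N$ is defined over $k$. Put $m=\dim U$.

The torsor $X$ and the connection $\nabla_0$ descend to the differential field generated over $k$ by a finite subset of $K$. Fix such a model, with affine coordinates on it and on its quotient by $N$. Let $S\subseteq L\Kb$ consist of this finite subset, the coordinates of $x_0$ and $z$, and the entries of $A_{x_0}(\nabla_0)$, $s$, $e$ and $f$. Apply Definition \ref{defi: expansions} with $n=m+3$. From now on we regard $X$, $Z$ and $\nabla_0$ as defined over $K_1$, and $z$ as a point of $Z(\Omega)$. Let $Y$ be the fibre of $X$ over this point, an $N$-torsor over $\Omega$.

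Fix $i$ and view $C_i((t))$ as an extension of $K_1$ via $\tau_i$. The matrix of $\nabla_0$ at $\tau_i(x_0)\in X(C_i((t)))$ has entries in $C_i[[t]]$. By Lemma \ref{lemma: normal form} with $a=0$, there is a point $x_i\in X(C_i((t)))$ that is horizontal for $\nabla_0$. Its image in $Z$ and $\tau_i(z)$ are two horizontal points of $Z(C((t)))$, so they differ by an element of $(G/N)(C)$. As $C$ is algebraically closed, there is $\gamma_i\in G(C)$ such that $x_i\gamma_i$ lies over $\tau_i(z)$. Thus $x_i\gamma_i$ is a point of $Y$ with values in the extension $\tau_i\colon\Omega\to C((t))$.

Each $\gamma_i^{-1}\fu\gamma_i$ spans $\fu\otimes_kC$. So we can choose $u_1,\ldots,u_m\in\fu$, one after the other, such that the elements $\gamma_i^{-1}u_i\gamma_i$ form a basis of $\fu\otimes_kC$. Note also that $s,e,f\in\fn\otimes_kC_i$ for every $i$, because their entries lie in $S\cap\kb$.

By Lemma \ref{lemma: lifts} and the density of $K_1$, the map
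$$\fn_X\to\prod_{i=1}^n\fn\otimes_kC_i((t)),\qquad b\mapsto(x_i^*(b))_i$$
has dense image. Choose $b$ such that $x_1^*(b),\ldots,x_n^*(b)$ have the polar parts
$$\frac{u_1}{t},\ \ldots,\ \frac{u_m}{t},\quad\frac st,\quad\frac et,\quad\frac{e}{t^2}+\frac ft,$$
and put $\nabla=\nabla_0+b$. The matrix of $\nabla$ at $x_i\gamma_i$ is $\gamma_i^{-1}x_i^*(b)\gamma_i$. Conjugation by $\gamma_i$ is an automorphism of $N_C$, so the polar parts of these $n$ matrices form a list as in Proposition \ref{prop: local criterion}. Hence there is no proper closed subgroup of $N_{\kb}$ to which they all reduce. By Lemma \ref{lemma: reduction}, the connection induced by $\nabla$ on $Y$ is Picard-Vessiot over $\Omega$.

By Lemma \ref{lemma: integral} it remains Picard-Vessiot over $\overline{\Omega}=\Lb$. In other words, $L[X_z]\otimes_L\Lb$ is simple with constants $\kb$. By faithful flatness $L[X_z]$ is simple, and its constants lie in $L\cap\kb=k$.
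\end{proof}

\begin{theo}[Lifting theorem]\label{theo: lifting}
Assume that $K$ has enough expansions, for example that $K$ is of geometric type. Let $G$ be a proalgebraic group over $k$ and $N$ a closed normal subgroup such that $N$ is algebraic and $\dim(G/N)<|K|$. Let $X$ be a $G$-torsor over $K$ such that $K[X]\otimes_k\kb$ is a domain. Then every Picard-Vessiot connection on $X/N$ lifts to a Picard-Vessiot connection on $X$.
\end{theo}
\begin{proof}
The morphism $X/N^o\to X/N$ is finite \'etale. So the derivation of $K[X/N]$ extends uniquely to $K[X/N^o]$, and by uniqueness the extension commutes with $G$. The domain $K[X/N^o]$ is simple by Lemma \ref{lemma: integral}. A constant in it is algebraic over $K(X/N)$, hence over $k$. It lies in $k$ because $K[X]\otimes_k\kb$ is a domain. So the connection on $X/N^o$ is Picard-Vessiot, and we may assume that $N$ is connected.

Put $Z=X/N$ and $L=K(Z)$, so that $\trdeg(L/K)<|K|$. Choose $N'$ as in (\ref{eq: fibre product}) and put $X'=X/N'$ and $Z'=X/NN'$. Then
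$$K[X]=K[X']\otimes_{K[Z']}K[Z].$$
The inclusion $K[Z']\subseteq L$ is a horizontal point of $Z'$. Proposition \ref{prop: connected kernel} gives a lift to $X'$ of the connection on $Z'$ such that $K[X']\otimes_{K[Z']}L$ is simple with constants $k$. Together with the connection on $Z$, it defines a connection on $X$.

The ring $K[X']\otimes_{K[Z']}L$ is the localization of the domain $K[X]$ at the non-zero elements of $K[Z]$. So $K[X]$ has constants $k$, and every non-zero differential ideal of $K[X]$ contains a non-zero element of $K[Z]$. As $K[Z]$ is simple, so is $K[X]$.
\end{proof}

\begin{cor}
Let $K$ be of geometric type, with any field of constants $k$, and let $G$ be an algebraic group over $k$. A $G$-torsor $X$ over $K$ has a Picard-Vessiot connection if and only if $K[X]\otimes_k\kb$ is a domain. In particular, every connected algebraic group over $k$ is a differential Galois group over $K$.
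\end{cor}
\begin{proof}
The condition is sufficient by Theorem \ref{theo: lifting} with $N=G$. It is necessary because $k$, being the field of constants of $K(X)$, is algebraically closed in $K(X)$. For connected $G$ it holds for the trivial torsor.
\end{proof}

\section{Absolute differential Galois groups}

From now on $k$ is algebraically closed.

\subsection{Embedding problems}

The \emph{linear closure} $\widetilde{K}$ of $K$ is the Picard-Vessiot extension for the family of all linear differential equations over $K$, and $\Gamma_K$ is its differential Galois group. The fixed field of $\Gamma_K^o$ is $\Kb$. For a proalgebraic group $G$ we write $\pi_0(G)$ for the profinite group $G/G^o$, so $\pi_0(\Gamma_K)=\Gal(K)$. A quotient map $\beta\colon\Gamma_K\to H$ defines an $H$-torsor $Z_\beta$ with a Picard-Vessiot connection, whose function field is the fixed field of $\ker(\beta)$.

An \emph{embedding problem} is a pair of quotient maps $\alpha\colon G\to H$ and $\beta\colon\Gamma_K\to H$. A \emph{solution} is a quotient map $\beta'\colon\Gamma_K\to G$ with $\alpha\beta'=\beta$. We call the problem \emph{small} if $\ker(\alpha)$ is algebraic and $\dim H<|K|$. The \emph{rank} of $H$ is the least cardinality of a directed set over which $H$ is a projective limit of algebraic groups. We use the following criterion.

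\begin{theo}[{\cite[Theorem 3.7]{BHHWa}}]\label{theo: criterion}
The group $\Gamma_K$ is free on a set of cardinality $|K|$ if and only if every embedding problem with $\ker(\alpha)$ algebraic and $H$ of rank less than $|K|$ has a solution.
\end{theo}

The embedding problems in this criterion are small. The lifting theorem reduces small embedding problems to a question about torsors in which the derivation plays no role.

\begin{lemma}\label{lemma: solve with torsor}
Assume that $K$ has enough expansions. Let $(\alpha,\beta)$ be a small embedding problem and let $X$ be an integral $G$-torsor with $X/\ker(\alpha)=Z_\beta$. Then there are a solution $\beta'$ and an isomorphism of $G$-torsors $Z_{\beta'}\simeq X$ over $Z_\beta$.
\end{lemma}
\begin{proof}
By Theorem \ref{theo: lifting}, the connection on $Z_\beta$ lifts to a Picard-Vessiot connection on $X$. Then $K(X)$ is a Picard-Vessiot extension of $K(Z_\beta)$ for a family of equations over $K$. By the uniqueness of Picard-Vessiot extensions, it embeds into $\widetilde{K}$ over $K(Z_\beta)$. Let $\beta'$ be the restriction map.
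\end{proof}

\begin{lemma}\label{lemma: solve projective}
Assume that $K$ has enough expansions and that $\Gal(K)$ is projective. A small embedding problem $(\alpha,\beta)$ has a solution if $\pi_0(\beta)\colon\Gal(K)\to\pi_0(H)$ lifts to a surjective morphism $\Gal(K)\to\pi_0(G)$.
\end{lemma}
\begin{proof}
The lift defines a Galois extension $K'/K$ with group $\pi_0(G)$ and an equivariant morphism $\Spec(K')\to Z_\beta/H^o$. Put $N=\ker(\alpha)\cap G^o$. Then $G/N\simeq\pi_0(G)\times_{\pi_0(H)}H$, and
$$Z=\Spec(K')\times_{Z_\beta/H^o}Z_\beta$$
is a $G/N$-torsor.

The field $K$ is perfect of cohomological dimension at most one. Over such a field, a surjection of algebraic groups induces a surjection on $H^1$ (\cite[Chapter III, \S2.4, Cor.~2]{Ser}). So, with $N'$ as in (\ref{eq: fibre product}), the $G/NN'$-torsor $Z'$ induced by $Z$ lifts to a $G/N'$-torsor $X'$. Then $X=X'\times_{Z'}Z$ is a $G$-torsor with $X/N=Z$. In particular, $X/\ker(\alpha)=Z_\beta$ and $X/G^o=\Spec(K')$. Being a torsor under the connected group $G^o$ over the field $K'$, the scheme $X$ is integral. Now apply Lemma \ref{lemma: solve with torsor}.
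\end{proof}

\subsection{Freeness and comparison}

Recall from \cite{Wib20} that a map from a set $B$ to $G(k)$ \emph{converges to $1$} if almost all elements of $B$ map to $1$ in each algebraic quotient of $G$. The free proalgebraic group on $B$ is universal for such maps. Applying the universal property to profinite groups shows that its group of components is the free profinite group on $B$.

\begin{prop}\label{prop: free}
Assume that $K$ has enough expansions. Then $\Gamma_K$ is a free proalgebraic group if and only if $\Gal(K)$ is a free profinite group of rank $|K|$. In this case $\Gamma_K$ is free on a set of cardinality $|K|$.
\end{prop}
\begin{proof}
Put $\kappa=|K|$. Assume that $\Gal(K)$ is free on a set $B$ of cardinality $\kappa$. In particular, it is projective. Let $(\alpha,\beta)$ be as in Theorem \ref{theo: criterion}. The group $\pi_0(H)$ has fewer than $\kappa$ open normal subgroups, so $\pi_0(\beta)$ maps infinitely many elements of $B$ to $1$. Lift the map $B\to\pi_0(H)$ along a continuous set-theoretic section of $\pi_0(\alpha)$ that preserves $1$. The kernel of $\pi_0(\alpha)$ is finite. So we can change the lift at finitely many of the elements that map to $1$, in such a way that its image contains this kernel. The resulting map converges to $1$ and defines a surjection $\Gal(K)\to\pi_0(G)$ that lifts $\pi_0(\beta)$. By Lemma \ref{lemma: solve projective} and Theorem \ref{theo: criterion}, $\Gamma_K$ is free on a set of cardinality $\kappa$.

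Conversely, assume that $\Gamma_K$ is free on a set $B$. Then $\Gal(K)$ is free on $B$. As $K$ has at most $\kappa$ finite extensions, $|B|\leq\kappa$. Suppose that $|B|<\kappa$. Let $\beta\colon\Gamma_K\to H=\Ga^B$ be the quotient map that takes the elements of $B$ to the standard basis vectors. Lemma \ref{lemma: solve with torsor}, applied to $G=H\times\Ga$ and $X=Z_\beta\times\Ga$, gives a quotient map $(\beta,\psi)\colon\Gamma_K\to H\times\Ga$. But $\psi$ vanishes on almost all elements of $B$, so by the universal property it is a finite linear combination of the components of $\beta$. This contradicts the surjectivity of $(\beta,\psi)$.
\end{proof}

The next proof is a back-and-forth argument of the kind used for saturated groups in \cite{Wib20}.

\begin{prop}\label{prop: comparison}
Let $K_1$ and $K_2$ be differential fields with constants $k$ that have enough expansions and the same cardinality $\kappa$. Then $\Gamma_{K_1}\simeq\Gamma_{K_2}$ in each of the following cases.
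\begin{enumerate}
\item $K_1=K_2$ as field extensions of $k$.
\item $\Gal(K_1)$ and $\Gal(K_2)$ are isomorphic and projective.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\Gamma_i=\Gamma_{K_i}$. A \emph{match} is a pair of quotient maps $\beta_i\colon\Gamma_i\to H$ $(i=1,2)$ onto the same group. In case (i) we include in the data an isomorphism of $H$-torsors $Z_{\beta_1}\simeq Z_{\beta_2}$, which need not respect the connections. In case (ii) we require that $\ker(\beta_i)\leq\Gamma_i^o$. There is a match with $\dim H=0$: take $H=1$ in case (i) and $H=\Gal(K_1)$ in case (ii).

Consider a match with $\dim H<\kappa$ and a coalgebraic subgroup $N_1$ of $\Gamma_1$. Put $G=\Gamma_1/(\ker(\beta_1)\cap N_1)$, with canonical maps $\beta_1'\colon\Gamma_1\to G$ and $\alpha\colon G\to H$. The kernel of $\alpha$ embeds into $\Gamma_1/N_1$, so $(\alpha,\beta_2)$ is a small embedding problem for $K_2$. In case (i), Lemma \ref{lemma: solve with torsor} with $X=Z_{\beta_1'}$ gives a solution $\beta_2'$ and an isomorphism $Z_{\beta_1'}\simeq Z_{\beta_2'}$ over the given one. In case (ii), $\pi_0(\alpha)$ is an isomorphism, so Lemma \ref{lemma: solve projective} gives a solution $\beta_2'$. In both cases $(\beta_1',\beta_2')$ is a match that refines the given one and has $\ker(\beta_1')\leq N_1$. The same construction works with the indices exchanged.

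Each $\Gamma_i$ has at most $\kappa$ coalgebraic subgroups, because there are only $\kappa$ linear differential equations over $K_i$. List those of both groups in a sequence of length $\kappa$. Treat them in turn by transfinite recursion, taking projective limits at limit ordinals. Each step raises $\dim H$ by a finite amount, so $\dim H<\kappa$ at every stage before $\kappa$. In the final match, $\ker(\beta_i)$ lies in all coalgebraic subgroups of $\Gamma_i$. So $\beta_1$ and $\beta_2$ are isomorphisms.
\end{proof}

\subsection{The main theorem and its consequences}

\begin{lemma}\label{lemma: examples}
The differential field $K$ is of geometric type in each of the following cases.
\begin{enumerate}
\item $0<\trdeg(K/k)<|K|$.
\item $K$ is algebraic over a differential field of geometric type with constants $k$.
\item $K$ is transcendental and differentially finitely generated over a differential field $F\supseteq k$.
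\item $K$ is a transcendental Picard-Vessiot extension of a differential subfield.
\end{enumerate}
\end{lemma}
\begin{proof}
Cases (i) and (ii) are clear. In case (iii), let $y_1,\ldots,y_d$ be a differential transcendence basis of $K/F$. If $d=0$, then $\trdeg(K/F)$ is finite. Otherwise, $K$ has finite non-zero transcendence degree over the differential field generated by $F$ and $\de(y_1),y_2,\ldots,y_d$.

In case (iv), let $G$ be the differential Galois group, so that $G^o\neq1$. It suffices to find a closed subgroup of dimension one, because $K$ has transcendence degree one over its fixed field. Suppose that some algebraic quotient of $G^o$ has a non-trivial unipotent element. Lift it to $G^o(k)$ and let $u\neq 1$ be the unipotent part of the lift. The maps $c\mapsto\exp(c\log u)$ to the algebraic quotients of $G^o$ are compatible and define a closed embedding $\Ga\to G^o$. If there is no such element, all algebraic quotients of $G^o$ are tori. Then $G^o$ is diagonalizable with a non-zero torsion free character group $\Lambda$. The image of a non-zero morphism $\Lambda\to\mathbb{Q}$ is the character group of a closed subgroup of dimension one.
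\end{proof}

\begin{lemma}\label{lemma: algebraic extension}
Let $K\subseteq K'\subseteq\Kb$. Then $\widetilde{K}$ is a linear closure of $K'$. So $\Gamma_{K'}$ is the preimage of $\Gal(K')$ in $\Gamma_K$. In particular, $\Gamma_{\Kb}=\Gamma_K^o$.
\end{lemma}
\begin{proof}
For finite $K'/K$ the first claim is proved in \cite[Section 2.2]{Wib23}. The general case follows, because every linear differential equation over $K'$ is defined over a finite extension of $K$. The other claims follow from the Galois correspondence.
\end{proof}

By Douady's theorem (\cite{Dou}), $\Gal(F(y))$ is free of rank $|F|$ if $F$ is algebraically closed and $y$ is transcendental over $F$. Open subgroups of a free profinite group of infinite rank are free of the same rank (\cite[Section 3.6]{RZ}), so the same holds for every one-variable function field over $F$. We can now prove the main theorem.

\begin{theo}\label{theo: main}
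Let $K$ be of geometric type, with algebraically closed constants $k$, and let $\Gamma$ be the free proalgebraic group over $k$ on a set of cardinality $|K|$.
\begin{enumerate}
\item $\Gamma_K$ is a free proalgebraic group if and only if $\Gal(K)$ is a free profinite group of rank $|K|$. In this case $\Gamma_K\simeq\Gamma$.
\item If $\Gal(K)$ is projective, then it is isomorphic to a closed subgroup of $\Gamma/\Gamma^o$, and $\Gamma_K$ is isomorphic to the preimage in $\Gamma$ of any such subgroup.
\item In all cases $\Gamma_K^o\simeq\Gamma^o$.
\item Any two derivations that make $K$ a differential field of geometric type with constants $k$ have isomorphic absolute differential Galois groups.
\end{enumerate}
\end{theo}
\begin{proof}
By Proposition \ref{prop: geometric type}, fields of geometric type have enough expansions. So (i) is Proposition \ref{prop: free} and (iv) is Proposition \ref{prop: comparison}~(i).

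For (ii), put $\kappa=|K|\geq|k|$ and let $(y_j)_{j<\kappa}$ be differential indeterminates over $k$. Let $F_0$ be the algebraic closure of the differential field generated over $k$ by $\de(y_0)$ and the $y_j$ with $j>0$. Then $K_0=F_0(y_0)$ is of geometric type, with constants $k$ and cardinality $\kappa$. By Douady's theorem and (i), we may identify $\Gamma_{K_0}$ with $\Gamma$.

The group $\Gal(K)$ has rank at most $\kappa$, so it is a quotient of $\pi_0(\Gamma)$. Being projective, it embeds into $\pi_0(\Gamma)=\Gal(K_0)$. Let $P$ be any closed subgroup of $\Gal(K_0)$ isomorphic to $\Gal(K)$, and let $K'\subseteq\overline{K_0}$ be its fixed field. Then $K'$ is of geometric type and has cardinality $\kappa$. By Proposition \ref{prop: comparison}~(ii), $\Gamma_K\simeq\Gamma_{K'}$. By Lemma \ref{lemma: algebraic extension}, $\Gamma_{K'}$ is the preimage of $P$ in $\Gamma$.

Finally, (iii) follows by applying (ii) to $\Kb$, since $\Gamma_{\Kb}=\Gamma_K^o$.
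\end{proof}

\begin{cor}\label{cor: relative Matzat}
Let $K$ be a differential field with constants $k$ that is a one-variable function field over an algebraically closed differential subfield $F\supseteq k$. Then the absolute differential Galois groups of $K$ and of its maximal abelian extension are free on sets of cardinality $|K|$.
\end{cor}
\begin{proof}
Both fields are of geometric type. The group $\Gal(K)$ is free of rank $|K|$, and so is its closed commutator subgroup (\cite[Section 25.4]{FJ}). Apply Theorem \ref{theo: main}~(i).
\end{proof}

If $K/k$ is finitely generated of transcendence degree $d\geq2$, then $\Gal(K)$ has cohomological dimension $d$ (\cite[Chapter II, \S4.2]{Ser}), so $\Gamma_K$ is not free. Parts (iii) and (iv) of Theorem \ref{theo: main} still apply to such fields.

The theorem also gives information on subgroups of infinite index in free proalgebraic groups. This complements the Nielsen-Schreier theorem for finite index subgroups in \cite{Wib23}.

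\begin{cor}
Let $\Gamma$ be the free proalgebraic group over $k$ on a set of cardinality $\kappa\geq|k|$, and let $\Delta$ be a closed subgroup containing $\Gamma^o$. Then $\Delta$ is a free proalgebraic group if and only if $\Delta/\Gamma^o$ is a free profinite group of rank $\kappa$.
\end{cor}
\begin{proof}
Let $K_0$ be as in the proof of Theorem \ref{theo: main}. By Lemma \ref{lemma: algebraic extension}, $\Delta$ is the absolute differential Galois group of an algebraic extension of $K_0$. Apply Theorem \ref{theo: main}~(i).
\end{proof}

Next we consider the tower of iterated linear closures studied in \cite{Mag} and \cite{MP}. Here no hypothesis on $K$ is needed.

\begin{cor}
Let $K$ be any differential field with algebraically closed constants, and let $\Gamma$ be free on a set of cardinality $|K|$. Put $K^{(0)}=K$ and let $K^{(n+1)}$ be the linear closure of $K^{(n)}$. Then either $K^{(n)}=\Kb$ for all $n\geq1$, or for all $n\geq1$ the identity component of the differential Galois group of $K^{(n+1)}/K^{(n)}$ is isomorphic to $\Gamma^o$.
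\end{cor}
\begin{proof}
If $K^{(1)}/K$ is algebraic, the first alternative holds by Lemma \ref{lemma: algebraic extension}. All fields $K^{(n)}$ have cardinality $|K|$. If $K^{(n)}/K^{(n-1)}$ is transcendental, then $K^{(n)}$ is of geometric type by Lemma \ref{lemma: examples}, so $\Gamma_{K^{(n)}}^o\simeq\Gamma^o$. This group is non-trivial, so $K^{(n+1)}/K^{(n)}$ is again transcendental. The claim follows by induction.
\end{proof}

Over $\CC$, Matzat's conjecture is a statement about compact Riemann surfaces. We end by showing that compactness is not needed.

\begin{theo}
Let $K$ be the field of meromorphic functions on a connected Riemann surface $\Sigma$, with the derivation given by a non-zero meromorphic vector field. Then $\Gamma_K$ is the free proalgebraic group over $\CC$ on a set of cardinality $2^{\aleph_0}$.
\end{theo}
\begin{proof}
By Propositions \ref{prop: Riemann surface} and \ref{prop: free}, it suffices to show that $\Gal(K)$ is free of rank $2^{\aleph_0}$. For compact $\Sigma$ this follows from Douady's theorem, so assume that $\Sigma$ is not compact. The rank of $\Gal(K)$ is at most $|K|=2^{\aleph_0}$. By the criterion of Chatzidakis and Melnikov (\cite[Prop.~3.5.11]{RZ}), it then suffices to show the following. If $\alpha\colon G\to H$ is a surjection of finite groups with kernel $N\neq1$, then every surjection $\beta\colon\Gal(K)\to H$ has $2^{\aleph_0}$ surjective lifts to $G$.

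Finite extensions of $K$ correspond to connected finite coverings of $\Sigma$ branched over a closed discrete set (\cite[\S8]{For}). So $\beta$ comes from a surjection $\pi_1(\Sigma\smallsetminus D)\to H$ with $D$ closed and discrete. Since $\Sigma\smallsetminus D$ is not compact, its fundamental group is free. Moreover, removing a further set $D'$ of $|N|-1$ points adds one free generator for each of them, given by a loop around that point. Lift the images of the old generators to $G$ and map the new generators onto $N\smallsetminus\{1\}$. This defines a surjective lift of $\beta$ whose branch locus outside $D$ is exactly $D'$. There are $2^{\aleph_0}$ choices for $D'$.
\end{proof}

\begin{thebibliography}{BHHW21b}

\bibitem[BV83]{BV} D.~G. Babbitt and V.~S. Varadarajan. Formal reduction theory of meromorphic differential equations: a group theoretic view. \emph{Pacific J. Math.} 109, 1983.

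\bibitem[BHHP21]{BHHP} A.~Bachmayr, D.~Harbater, J.~Hartmann and F.~Pop. Large fields in differential Galois theory. \emph{J. Inst. Math. Jussieu} 20, 2021. arXiv:1710.03183.

\bibitem[BHHW18]{BHHW18} A.~Bachmayr, D.~Harbater, J.~Hartmann and M.~Wibmer. Differential embedding problems over complex function fields. \emph{Doc. Math.} 23, 2018. arXiv:1610.09336.

\bibitem[BHHW21a]{BHHWa} A.~Bachmayr, D.~Harbater, J.~Hartmann and M.~Wibmer. Free differential Galois groups. \emph{Trans. Amer. Math. Soc.} 374, 2021. arXiv:1904.07806.

\bibitem[BHHW21b]{BHHWb} A.~Bachmayr, D.~Harbater, J.~Hartmann and M.~Wibmer. The differential Galois group of the rational function field. \emph{Adv. Math.} 381, 2021. arXiv:2004.05906.

\bibitem[BW26]{BW} J.~Bell and M.~Wibmer. A Gasch\"utz Lemma for linear algebraic groups with applications to the Riemann-Hilbert correspondence. arXiv:2610.38919.

\bibitem[CMS05]{CMS} W.~J. Cook, C.~Mitschi and M.~F. Singer. On the constructive inverse problem in differential Galois theory. \emph{Comm. Algebra} 33, 2005.

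\bibitem[Dou64]{Dou} A.~Douady. D\'etermination d'un groupe de Galois. \emph{C. R. Acad. Sci. Paris} 258, 1964.

\bibitem[FW]{FW} R.~Feng and M.~Wibmer. Differential Galois groups, specializations and Matzat's conjecture. \emph{Mem. Amer. Math. Soc.} arXiv:2209.01581.

\bibitem[For81]{For} O.~Forster. \emph{Lectures on Riemann surfaces}. Springer, 1981.

\bibitem[FG09]{FG} E.~Frenkel and B.~Gross. A rigid irregular connection on the projective line. \emph{Ann. of Math.} 170, 2009.

\bibitem[FJ08]{FJ} M.~D. Fried and M.~Jarden. \emph{Field arithmetic}. Third edition, Springer, 2008.

\bibitem[Hum75]{Hum} J.~E. Humphreys. \emph{Linear algebraic groups}. Springer, 1975.

\bibitem[JL07]{JL} L.~Juan and A.~Ledet. Equivariant vector fields on non-trivial $\mathrm{SO}_n$-torsors and differential Galois theory. \emph{J. Algebra} 312, 2007.

\bibitem[Kos59]{Kos} B.~Kostant. The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group. \emph{Amer. J. Math.} 81, 1959.

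\bibitem[Mag22]{Mag} A.~R. Magid. The complete Picard Vessiot closure. arXiv:2203.00705.

\bibitem[MP26]{MP} D.~Meretzky and A.~Pillay. Galois theory, automorphism groups of prime models, and the Picard-Vessiot closure. arXiv:2601.04076.

\bibitem[MS96]{MS} C.~Mitschi and M.~F. Singer. Connected linear groups as differential Galois groups. \emph{J. Algebra} 184, 1996.

\bibitem[Obe03]{Obe} T.~Oberlies. \emph{Einbettungsprobleme in der Differentialgaloistheorie}. Dissertation, Universit\"at Heidelberg, 2003.

\bibitem[vdPS03]{vdPS} M.~van der Put and M.~F. Singer. \emph{Galois theory of linear differential equations}. Springer, 2003.

\bibitem[RZ10]{RZ} L.~Ribes and P.~Zalesskii. \emph{Profinite groups}. Second edition, Springer, 2010.

\bibitem[Ser97]{Ser} J.-P. Serre. \emph{Galois cohomology}. Springer, 1997.

\bibitem[Wib20]{Wib20} M.~Wibmer. Free proalgebraic groups. \emph{\'Epijournal G\'eom. Alg\'ebrique} 4, Art.~1, 2020.

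\bibitem[Wib23]{Wib23} M.~Wibmer. Subgroups of free proalgebraic groups and Matzat's conjecture for function fields. \emph{Israel J. Math.} 253, 2023. arXiv:2102.02553.

\bibitem[Wib24]{Wib24} M.~Wibmer. Regular singular differential equations and free proalgebraic groups. \emph{Bull. Lond. Math. Soc.} 56, 2024.

\end{thebibliography}
\end{document}
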